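\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{{\bf Fiedler values and pointwise spectral bounds for graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the second Laplacian eigenvalues of the induced subgraphs of a graph control all of its low spectrum, and do so at nearly every vertex. Suppose that each $m$-vertex induced subgraph of an $n$-vertex graph has $\lambda_2=O(m^{-\alpha})$. Then $\lambda_k=O((k/n)^{\alpha})$ for $k\le n/8$, and the eigenvectors with eigenvalue at most $\lambda\le 1$ place squared mass $\Omega((\e\lambda)^{1/\alpha})$ on each of at least $(1-\e)n$ vertices. No embedding, metric or degree bound is assumed.

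For planar graphs, this gives a pointwise form of the bound of Kelner, Lee, Price, and Teng, with an exceptional set of optimal size. For bounded-degree sphere packings in $\mathbb R^d$, and quasi-packings in Ahlfors regular spaces, it gives the Weyl bound $\lambda_k=O((k/n)^{2/d})$, answering a question of Lee. The same argument yields a pointwise form of Korevaar's theorem for Riemannian manifolds.
\end{abstract}

\section{Introduction}

Upper bounds on the eigenvalues $0=\lambda_1\le\lambda_2\le\cdots\le\lambda_n$ of the graph Laplacian explain why spectral partitioning succeeds on many graph families, and they limit how fast a random walk can spread. Such bounds have usually been found in two stages: first for the Fiedler value $\lambda_2$, and later, by a harder argument, for $\lambda_k$. This paper shows that the second stage is a formal consequence of the first.

\head{Bounds on the Fiedler value.}
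Spielman and Teng \cite{ST} proved that an $n$-vertex planar graph of maximum degree $\Delta$ satisfies
\begin{equation}\label{eq:ST}
\lambda_2\le 8\Delta/n,
\end{equation}
and that $\lambda_2=O(n^{-2/d})$ for well-shaped meshes in $\mathbb R^d$. Biswal, Lee, and Rao \cite{BLR} treated graphs with an excluded minor. Kolbe and Spalding-Jamieson \cite{KSJ} recently obtained $\lambda_2=O(\Delta(g+1)/n)$ in genus $g$, and $\lambda_2=O(\Delta h^2(\log h)^2/n)$ for $K_h$-minor-free graphs.

\head{Higher eigenvalues and the spectral function.}
Kelner, Lee, Price, and Teng \cite{KLPT} proved that $\lambda_k=O(\Delta k/n)$ in every proper minor-closed family. Their proof uniformizes the graph by a spreading metric, and relies on padded partitions and on crossing inequalities for subset flows. See \cite{ACS,KSJ} for improved dependence on the genus and the excluded minor.

Lee \cite{Lee18,Lee21} developed metric uniformization in two further directions. The first is higher dimension. For bounded-degree sphere packings in $\mathbb R^d$, and more generally for quasi-packings, he showed that there are $\Omega(n\lambda^{d/2}/\log^2(e/\lambda))$ eigenvalues below $\lambda$. He asked whether the logarithmic factor can be removed \cite[\S1.4]{Lee18}.

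The second is localization. Let $u_1,\dots,u_n$ be orthonormal eigenvectors, and define the {\em spectral function}
$$
e_\lambda(x)=\sum_{j:\lambda_j\le\lambda}u_j(x)^2 .
$$
Its sum over $x$ counts the eigenvalues that are at most $\lambda$. An eigenvalue bound therefore controls only the average of $e_\lambda$, which could be carried by a few vertices. To understand the random walk from a typical starting point, one needs a bound at most vertices. For distributional limits of bounded-degree planar graphs, Lee showed that the return probability at time $2T$ is below $\delta/T$ with probability $O(\delta^{1/17})$, once $T$ is large in terms of $\delta$ \cite[\S1.3]{Lee21}.

\head{Our contribution.}
Both problems are addressed by one theorem about arbitrary graphs.

\begin{theorem}[Fiedler values control the spectrum]\label{thm:main}
There is a universal constant $C$ with the following property. Let $G=(V,E)$ be an $n$-vertex graph, let $\Lambda>0$ and $0<\alpha\le2$, and suppose that
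\begin{equation}\label{eq:hyp}
\lambda_2(G[U])\le\Lambda|U|^{-\alpha}\qquad\text{for all }U\subseteq V\text{ with }|U|\ge2 .
\end{equation}
Then $\lambda_k(G)\le C\alpha^{-2}\Lambda\,(k/n)^\alpha$ for $1\le k\le n/8$. Moreover, for $0<\lambda\le\Lambda$ and $0<\e\le1$,
$$
\#\left\{x\in V: e_\lambda(x)<\tfrac14(\e\lambda/\Lambda)^{1/\alpha}\right\}\le C\alpha^{-2}\e n .
$$
\end{theorem}

Theorem \ref{thm:general} allows any rate of decay in \eqref{eq:hyp}. The eigenvalue bound is tight in every family that is closed under induced subgraphs and disjoint unions and whose largest Fiedler values are of order $m^{-\alpha}$; see Remark \ref{rem:unions}. Combined with \eqref{eq:ST}, it recovers the planar theorem of \cite{KLPT}, and it gives the following strengthening.

\begin{theorem}[Planar graphs]\label{thm:planar}
Let $G$ be an $n$-vertex planar graph of maximum degree $\Delta$. For $0<\lambda\le\Delta$ and $\e>0$, all but $O(\e n)$ vertices satisfy $e_\lambda(x)\ge\e\lambda/\Delta$.
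\end{theorem}

The bound $O(\e n)$ is optimal, already for trees of maximum degree three (Remark \ref{rem:trees}). By \cite{KSJ}, the theorem holds in genus $g$ with $\Delta$ replaced by $\Delta(g+1)$, and for $K_h$-minor-free graphs with $\Delta$ replaced by $\Delta h^2(\log h)^2$. For return probabilities, Corollary \ref{cor:walk} improves $O(\delta^{1/17})$ to $O(\delta)$ when the degrees are bounded.

The next theorem answers Lee's question. Quasi-packings are defined in Section \ref{sec:packings}; they include the tangency graphs of all sphere packings in $\mathbb R^d$. Write $\Delta_G(s)$ for the sum of the $\lfloor s\rfloor$ largest degrees of $G$.

\begin{theorem}[Weyl bound for packings]\label{thm:packing}
Let $d\ge2$, and let $G$ be an $n$-vertex graph of maximum degree $\Delta$ that is $(\tau,M)$-quasi-packed in an Ahlfors $d$-regular space $Y$. There is a constant $C=C(Y,\tau,M)$ such that
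$$
\lambda_k(G)\le C\Delta\,(k/n)^{2/d}\qquad\text{for }1\le k\le n .
$$
For $k\le8^{-d}n$ we have the stronger bound $\lambda_k(G)\le \frac Cn\,\Delta_G\big(n(k/n)^{2/d}\big)$.
\end{theorem}

Cubical grids show that the dependence on $k$ and $n$ is tight. For $d=2$, the second bound has the form that Lee \cite{Lee21} established for planar graphs.

\head{The Riemannian setting.}
Korevaar \cite{Korevaar} extended the bounds of Hersch \cite{Hersch} and Yang and Yau \cite{YY} to all eigenvalues. He proved that $\lambda_k=O((g+1)k/\vol(X))$ on an orientable surface $X$ of genus $g$, and that $\lambda_k=O((k/\vol(X))^{2/d})$ throughout a conformal class in dimension $d$. These bounds also hold pointwise, uniformly in the metric.

\begin{theorem}[Pointwise Korevaar bound]\label{thm:riem}
Let $X$ be a closed connected Riemannian manifold of dimension $d\ge2$. For all $\lambda,\e>0$,
$$
\vol\left\{x\in X:e_\lambda(x)<(\e\lambda)^{d/2}\right\}\le C\e\,\vol(X),
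$$
where $C$ depends only on the conformal class of $X$. For an orientable surface of genus $g$, one can take $C=O(g+1)$.
\end{theorem}

\head{Related work and scope.}
Hypothesis \eqref{eq:hyp} is essentially a bound on the $L^2$ Poincar\'e profile of Hume, Mackay, and Tessera \cite{HMT}. Oveis Gharan and Trevisan \cite{OGT} relate $\lambda_k$ to the expansion of induced subgraphs, with losses polynomial in $k$. For minor-free graphs, \cite{KSJ} passes from $k=2$ to general $k$ by an expander decomposition within the flow framework of \cite{KLPT}.

The eigenvalue counts that Theorem \ref{thm:main} gives for minor-closed families are known. What is new is the general implication, the pointwise estimates, and Theorem \ref{thm:packing}. Our argument does not improve the known Fiedler bounds for minor-closed families. It gives neither sharp constants, as \cite{KNPP} does on the sphere, nor the additive dependence on the genus found in \cite{ACS,KSJ}.

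\subsection{Outline of our approach}

Consider a bounded-degree planar graph. We aim to partition it into parts of size at most $r$, each carrying a bump function, so that the bumps equal $1$ on most vertices and have total energy $O(n/r)$. The model is the recursive use of separators by Lipton and Tarjan \cite{LT} and Frederickson \cite{Fred}. Separators themselves are too expensive here: in a grid, the indicator functions of the parts have total energy $\Omega(n/\sqrt r)$.

\head{Cuts without rounding.}
We therefore never round a Fiedler vector to a set. A cut will be a function with values in $[0,1]$ that takes each of the values $0$ and $1$ on a constant fraction of the vertices. In Section \ref{sec:cuts} we build one of energy $O(1)$, using the dyadic truncation of Maz'ya \cite{Mazya} and the usual accumulation of unbalanced cuts into a balanced one (as in \cite{ST}).

\head{Thin collars.}
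Vertices where a cut takes intermediate values are lost to the recursion. We can restrict this loss to a $1/N$ fraction of any prescribed measure, at the price of a factor $O(N)$ in energy. There are few large pieces, so they can afford a large $N$. When $N$ is chosen according to the size of the piece, both the loss and the energy form convergent series. This is done in Section \ref{sec:partitions}.

\head{Adapting the partition to the bad set.}
A bump of small energy is close to its projection onto the low eigenvectors. This forces $e_\lambda$ to be large at most points where the bump equals $1$. Lee \cite{Lee21} used disjoint capacitors in this way to bound return probabilities. The optimal exceptional set comes from one more observation, made in Section \ref{sec:spectral}: the prescribed measure can be the counting measure on the set where $e_\lambda$ is small. The collars then need to miss only half of that set, however small it is.

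\subsection{Preliminaries}

We write $A\lesssim B$ for $A=O(B)$, and $t_+=\max(t,0)$. The Laplacian of a graph is $L=D-A$, the degree matrix minus the adjacency matrix.

Throughout, $X$ is either the vertex set of a finite graph with the counting measure, or a closed Riemannian manifold with its volume. In the second case, all sets are Borel and all functions are Lipschitz. We write $|U|$ for the measure of $U\subseteq X$, $\|f\|$ for the $L^2$ norm, and $\supp(f)=\{f\ne0\}$. The {\em energy} of $f$ in $U$ is
$$
\En_U(f)=\sum_{xy\in E:\;x,y\in U}(f(x)-f(y))^2
\qquad\text{or}\qquad
\En_U(f)=\int_U|\nabla f|^2,
$$
respectively, and $\En=\En_X$. If $\Pi_\lambda$ is the orthogonal projection onto the eigenfunctions with eigenvalue at most $\lambda$, then
\begin{equation}\label{eq:proj}
\|f-\Pi_\lambda f\|^2\le\En(f)/\lambda .
\end{equation}

\begin{fact}\label{fact:slice}
If $f=\sum_if_i$ and each $f_i$ is a nondecreasing function of $f$, then $\sum_i\En_U(f_i)\le\En_U(f)$.
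\end{fact}

Indeed, the increments of the $f_i$ along an edge all have the same sign. On a manifold, their gradients are almost everywhere non-negative multiples of $\nabla f$.

\section{Fiedler values and balanced cuts}\label{sec:cuts}

\begin{definition}
For $0<\beta\le\frac12$, a {\em $\beta$-cut} of $U\subseteq X$ is a function $h:X\to[0,1]$ such that $U\cap\{h=0\}$ and $U\cap\{h=1\}$ both have measure at least $\beta|U|$.
\end{definition}

In this section $X=V$ is the vertex set of a graph $G$. We first extract a single bump from a Fiedler vector.

\begin{lemma}\label{lem:bump}
Let $|W|\ge2$ and $\lambda_2(G[W])\le\lambda$, where $\lambda>0$. There are a function $b:W\to[0,1]$ and a nonempty set $Q\subseteq W$ such that $b=1$ on $Q$ and
$$
|\supp(b)|\le\min\{8|Q|,\,|W|/2\},\qquad\En_W(b)\le24\lambda|Q| .
$$
\end{lemma}

\begin{proof}
Let $u\perp\mathbf 1$ be an eigenvector for $\lambda_2(G[W])$, and let $z$ be a median of $u$. Then $\|u-z\|\ge\|u\|$, and the energies of $(u-z)_+$ and $(z-u)_+$ sum to at most $\En_W(u)$. So one of these two functions, call it $f$, is non-zero and satisfies $\En_W(f)\le\lambda\|f\|^2$. Also $|\supp(f)|\le|W|/2$.

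For $i\in\mathbb Z$, put $A_i=\{f\ge2^i\}$ and $f_i=\min\{1,(2^{-i}f-1)_+\}$. Thus $f_i$ vanishes outside $A_i$ and equals $1$ on $A_{i+1}$, and $f=\sum_i2^if_i$. Let $\sigma=\sum_i4^i|A_{i+1}|$. Summing a geometric series at each vertex gives
$$
4\sigma=\sum_i4^i|A_i|\ge\tfrac13\|f\|^2 .
$$
By Fact \ref{fact:slice}, $\sum_i4^i\En_W(f_i)\le\En_W(f)\le12\lambda\sigma$. Hence
$$
\sum_i4^i\left(|A_i|+\frac{\En_W(f_i)}{3\lambda}\right)\le8\sum_i4^i|A_{i+1}| .
$$
It follows that some $i$ with $A_{i+1}\ne\emptyset$ has $|A_i|+\En_W(f_i)/(3\lambda)\le8|A_{i+1}|$. Take $b=f_i$ and $Q=A_{i+1}$.
\end{proof}

\begin{lemma}[Balanced cuts]\label{lem:cut}
Let $|U|=m\ge2$ and $\lambda>0$. Suppose that $\lambda_2(G[W])\le\lambda$ for every $W\subseteq U$ with $|W|>3m/4$. Then $U$ has a $\frac1{32}$-cut $h$ with $\En_U(h)\le18\lambda m$.
\end{lemma}

\begin{proof}
We maintain a function $h:U\to[0,1]$ and a set $K\subseteq U$ such that
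\begin{equation}\label{eq:inv}
h=1\text{ on }K,\qquad|\supp(h)|\le8|K|,\qquad\En_U(h)\le24\lambda|K| .
\end{equation}
Start with $h=0$ and $K=\emptyset$. While $|\supp(h)|<m/4$, the set $W=U\setminus K$ has more than $3m/4$ vertices, and in particular at least two. Let $b$ and $Q$ be given by Lemma \ref{lem:bump} for $W$. Put $K'=K\cup Q$, and let $h'=\max(h,b)$ on $W$ and $h'=1$ on $K$.

On an edge inside $W$, the increment of $h'$ is in absolute value at most the larger of those of $h$ and $b$. On an edge from $x\in W$ to $K$, it is $1-h'(x)\le1-h(x)$. On an edge inside $K$, it is zero. Therefore $\En_U(h')\le\En_U(h)+\En_W(b)$, and $(h',K')$ satisfies \eqref{eq:inv}.

Since $K$ grows, the process ends. Each step adds at most $m/2$ vertices to the support, so at the end $m/4\le|\supp(h)|<3m/4$. By \eqref{eq:inv}, we then have $m/32\le|K|<3m/4$, which gives both assertions. Extend $h$ by zero outside $U$.
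\end{proof}

\section{Partitions of small energy}\label{sec:partitions}

In this section and the next, $X$ is a graph or a manifold. For a nonincreasing function $\psi:(0,\infty)\to(0,\infty)$, put
$$
I_\psi(r)=\left(\int_{r/2}^\infty\sqrt{\psi(s)}\,\frac{ds}s\right)^2 .
$$
For $0<\alpha\le2$, a direct computation shows that
\begin{equation}\label{eq:power}
\psi(s)=\Lambda s^{-\alpha}\quad\Longrightarrow\quad I_\psi(r)\le16\,\alpha^{-2}\Lambda r^{-\alpha}.
\end{equation}
Say that $X$ is {\em $(\beta,\psi)$-divisible above $r$} if every $U\subseteq X$ with $|U|>r$ has a $\beta$-cut $h$ with $\En_U(h)\le\psi(|U|)\,|U|$.

\begin{theorem}[Partitions]\label{thm:partition}
Suppose that $X$ is $(\beta,\psi)$-divisible above $r>0$. Let $\nu$ be any finite measure on $X$, and let $0<\delta\le1$. There are a finite partition $\mathcal P$ of $X$ into sets of measure at most $r$, and functions $f_P:X\to[0,1]$ with $\supp(f_P)\subseteq P$ for $P\in\mathcal P$, such that
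$$
\nu\Big(\bigcup_{P\in\mathcal P}\{f_P=1\}\Big)\ge(1-\delta)\,\nu(X)
\qquad\text{and}\qquad
\sum_{P\in\mathcal P}\En(f_P)\le\frac{24}{\beta^2\delta}\,|X|\,I_\psi(r).
$$
If $|X|\le r$, the partition has a single part.
\end{theorem}

Note that the energy bound does not depend on $\nu$. We begin with one step of the recursion.

\begin{lemma}[Splitting]\label{lem:split}
Let $h$ be a $\beta$-cut of $U$, let $f:X\to[0,1]$ vanish outside $U$, and let $N\ge1$ be an integer. There are a partition $U=U^+\cup U^-$, functions $f^\pm:X\to[0,1]$ vanishing outside $U^\pm$, and a set $Z\subseteq U$ such that:
\begin{enumerate}
\item $|U^\pm|\le(1-\beta)|U|$;
\item $f^\pm=f$ on $U^\pm\setminus Z$, and $\nu(Z)\le2\nu(U)/N$;
\item $\En(f^+)+\En(f^-)\le\En(f)+8N\,\En_U(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le\ell\le2N$, let $h_\ell=\min\{1,(2Nh-\ell+1)_+\}$, so that $\sum_\ell h_\ell=2Nh$. For $1\le i\le N$, put
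$$
g_i^+=h_{2i},\qquad g_i^-=1-h_{2i-1},\qquad Z_i=U\cap\left\{\tfrac{i-1}N<h<\tfrac iN\right\}.
$$
The sets $Z_i$ are disjoint, so fewer than $N/2$ indices have $\nu(Z_i)>2\nu(U)/N$. By Fact \ref{fact:slice}, the numbers $\En_U(g_i^+)+\En_U(g_i^-)$ sum to at most $4N^2\En_U(h)$, so fewer than $N/2$ of them exceed $8N\En_U(h)$. Fix an index $i$ of neither kind, and write $g^\pm=g_i^\pm$ and $Z=Z_i$.

Let $a=(2i-1)/(2N)$, and define
$$
U^+=U\cap\{h>a\},\qquad U^-=U\cap\{h\le a\},\qquad f^\pm=\min(f,g^\pm).
$$
Since $0<a<1$, the first property holds. The function $g^\pm$ vanishes on $U^\mp$ and equals $1$ on $U^\pm\setminus Z$. So $f^\pm$ vanishes outside $U^\pm$, and the second property holds. For the third, it suffices to prove that
\begin{equation}\label{eq:glue}
\En(f^+)+\En(f^-)\le\En(f)+\En_U(g^+)+\En_U(g^-).
\end{equation}

In a graph, we compare the contributions of each edge $xy$. Edges that miss $U$ contribute nothing to the left side. If only $x$ lies in $U$, the left side receives $f^+(x)^2+f^-(x)^2\le f(x)^2=(f(x)-f(y))^2$. If $x,y\in U^+$, then $f^-$ vanishes at both ends, and the increment of $f^+$ is in absolute value at most the larger of those of $f$ and $g^+$. The case $x,y\in U^-$ is symmetric. Finally, if $x\in U^+$ and $y\in U^-$, the left side receives
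$$
f^+(x)^2+f^-(y)^2\le(g^+(x)-g^+(y))^2+(g^-(x)-g^-(y))^2,
$$
because $g^+(y)=g^-(x)=0$.

On a manifold, $\nabla f^\pm=0$ almost everywhere outside $U^\pm$, and $|\nabla f^\pm|^2\le|\nabla f|^2+|\nabla g^\pm|^2$ almost everywhere on $U^\pm$. Integrating gives \eqref{eq:glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partition}]
If $|X|\le r$, take one part and the constant function $1$. Otherwise, let $q=1/(1-\beta)$, so that $q\le2$ and $\ln q\ge\beta$. Say that $U$ has {\em level} $j$ if $rq^j<|U|\le rq^{j+1}$. Below, $j$ ranges over the non-negative integers with $rq^j<|X|$. Put
$$
\psi_j=\psi(rq^j),\qquad\Gamma=\sum_j\sqrt{\psi_j},\qquad
N_j=\left\lceil\frac{2\Gamma}{\delta\sqrt{\psi_j}}\right\rceil\le\frac{3\Gamma}{\delta\sqrt{\psi_j}} .
$$
Since $\psi\ge\psi_j$ on $[rq^{j-1},rq^j]$, we have $\Gamma^2\le I_\psi(r)/\beta^2$.

Start with the single part $X$, carrying the function $1$. As long as some part $U$ has $|U|>r$, let $j$ be its level, and choose a $\beta$-cut of $U$ whose energy in $U$ is at most $\psi_j|U|$. Split $U$ and its function by Lemma \ref{lem:split}, with $N=N_j$.

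Both new parts have lower level than $U$. So the process ends after finitely many steps, and the parts that are split at any one level are pairwise disjoint. A point that lies in none of the sets $Z$ has value $1$ under the function of its final part. The sets $Z$ have total $\nu$-measure at most
$$
\sum_j\frac{2\nu(X)}{N_j}\le\delta\,\nu(X)\sum_j\frac{\sqrt{\psi_j}}\Gamma=\delta\,\nu(X).
$$
The initial function has zero energy, so the final functions have total energy at most
$$
\sum_j8N_j\psi_j|X|\le\frac{24\,\Gamma^2}\delta|X| . \qedhere
$$
\end{proof}

\section{Lower bounds on the spectral function}\label{sec:spectral}

Call an operator of the form $Af(x)=\langle a_x,f\rangle$ a {\em $t$-smoothing} if $\|f-Af\|^2\le t\,\En(f)$ for all $f$. By \eqref{eq:proj}, the projection $\Pi_\lambda$ is a $(1/\lambda)$-smoothing. Its kernel is $a_x=\sum_{\lambda_j\le\lambda}u_j(x)u_j$, so that $\|a_x\|^2=e_\lambda(x)$.

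\begin{lemma}\label{lem:test}
Let $A$ be a $t$-smoothing and let $S=\{x:\|a_x\|^2<1/(4r)\}$. Suppose that $f_1,\dots,f_m:X\to[0,1]$ have supports of measure at most $r$. Then
$$
\Big|S\cap\bigcup_i\{f_i=1\}\Big|\le4t\sum_i\En(f_i).
$$
\end{lemma}

\begin{proof}
For $x\in S$ we have $|Af_i(x)|\le\|a_x\|\sqrt r<\frac12$. Hence $f_i-Af_i>\frac12$ on $S\cap\{f_i=1\}$. This set therefore has measure at most $4\|f_i-Af_i\|^2\le4t\,\En(f_i)$.
\end{proof}

\begin{theorem}[Exceptional sets]\label{thm:local}
If $X$ is $(\beta,\psi)$-divisible above $r$ and $A$ is a $t$-smoothing, then
$$
\left|\left\{x:\|a_x\|^2<\frac1{4r}\right\}\right|\le\frac{384}{\beta^2}\,t\,I_\psi(r)\,|X| .
$$
\end{theorem}

\begin{proof}
Let $S$ be the set on the left. Apply Theorem \ref{thm:partition} with $\nu(U)=|U\cap S|$ and $\delta=\frac12$. By Lemma \ref{lem:test},
$$
\frac{|S|}2\le4t\sum_P\En(f_P)\le\frac{192}{\beta^2}\,t\,I_\psi(r)\,|X| . \qedhere
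$$
\end{proof}

\section{Spectra of graphs and manifolds}

\subsection{Graphs}\label{sec:graphs}

Combining Sections \ref{sec:cuts} and \ref{sec:spectral} gives the general form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:general}
Let $G$ be an $n$-vertex graph and let $\varphi:(0,\infty)\to(0,\infty)$ be nonincreasing. Suppose that $\lambda_2(G[U])\le\varphi(|U|)$ whenever $|U|\ge2$. Then for all $r\ge1$ and $\lambda>0$,
\begin{equation}\label{eq:general}
\#\left\{x:e_\lambda(x)<\frac1{4r}\right\}\le C_0\,\frac{I_\varphi(r/2)}\lambda\,n,
\end{equation}
where $C_0$ is a universal constant. Consequently, $\lambda_k\le2C_0\,I_\varphi\big(n/(16k)\big)$ for $1\le k\le n/8$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:cut}, $G$ is $(\frac1{32},\psi)$-divisible above every $r\ge1$, where $\psi(s)=18\varphi(s/2)$. We have $I_\psi(r)=18I_\varphi(r/2)$. So \eqref{eq:general} follows from Theorem \ref{thm:local} with $A=\Pi_\lambda$.

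Now take $r=n/(8k)$ and $\lambda=2C_0I_\varphi(r/2)$, which we may assume is finite. At least $n/2$ vertices have $e_\lambda(x)\ge2k/n$. Thus $\sum_xe_\lambda(x)\ge k$, which means that $\lambda_k\le\lambda$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:planar}]
For Theorem \ref{thm:main}, take $\varphi(s)=\Lambda s^{-\alpha}$ and use \eqref{eq:power}. The pointwise bound is \eqref{eq:general} with $r=(\Lambda/(\e\lambda))^{1/\alpha}\ge1$.

Induced subgraphs of a planar graph are planar, so \eqref{eq:ST} gives \eqref{eq:hyp} with $\alpha=1$ and $\Lambda=8\Delta$. For $\e\le\frac1{32}$, Theorem \ref{thm:planar} is then Theorem \ref{thm:main} with $32\e$ in place of $\e$. For larger $\e$ there is nothing to prove.
\end{proof}

We next turn to random walks. Let $p_T(x,y)$ be the $T$-step transition probability of the simple random walk. Let $(\xi_t)$ be the continuous-time walk with generator $-L$, started at a uniformly random vertex, and let $\mathsf H$ denote Shannon entropy in natural units.

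\begin{corollary}[Random walks]\label{cor:walk}
Suppose that $G$ satisfies \eqref{eq:hyp}, has maximum degree $\Delta$, and has no isolated vertices. Then for all integers $T\ge1$ and all $\delta,t>0$,
\begin{gather}
\#\{x:p_{2T}(x,x)<\delta\,T^{-1/\alpha}\}\le C(\alpha,\Lambda,\Delta)\,\delta^\alpha n,\label{eq:return}\\
\mathsf H(\xi_t\mid\xi_0)\le\tfrac1\alpha\ln(1+\Lambda t)+C(\alpha).\label{eq:entropy}
\end{gather}
\end{corollary}

\begin{proof}
Let $A$ be the $T$-step transition operator. We have $(1-\theta^T)^2\le2T(1-\theta)$ for $\theta\in[-1,1]$. Applying the spectral theorem in the degree-weighted inner product gives
$$
\sum_x\deg(x)\,(f(x)-Af(x))^2\le2T\,\En(f).
$$
So $A$ is a $2T$-smoothing. By reversibility, $p_{2T}(x,x)\ge\Delta^{-1}\sum_yp_T(x,y)^2=\|a_x\|^2/\Delta$. For $\delta\le1/(4\Delta)$, inequality \eqref{eq:return} follows from Lemma \ref{lem:cut} and Theorem \ref{thm:local} with $r=T^{1/\alpha}/(4\Delta\delta)\ge1$. For larger $\delta$ it is trivial.

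For $j\ge0$, apply Theorem \ref{thm:partition} with the counting measure, $r_j=2^j(1+\Lambda t)^{1/\alpha}$, and $\delta_j=2^{-\alpha j/2}$. Call the partition $\mathcal P_j$. The matrix $e^{-tL}$ has non-negative entries, and $e^{-tL}\succeq I-tL$. So the probability that $\xi_0$ and $\xi_t$ lie in the same part of $\mathcal P_j$ is at least
$$
\frac1n\sum_P\langle f_P,e^{-tL}f_P\rangle\ge\frac1n\sum_P\left(\|f_P\|^2-t\,\En(f_P)\right)\ge1-O_\alpha(2^{-\alpha j/2}).
$$
Let $J$ be the first index for which this event occurs; it is finite because $\mathcal P_j$ is trivial for $r_j\ge n$. Then $\mathbb EJ=O_\alpha(1)$, and hence $\mathsf H(J)=O_\alpha(1)$. Given $\xi_0$ and $J$, the vertex $\xi_t$ lies in a known set of size at most $r_J$. Therefore $\mathsf H(\xi_t\mid\xi_0)\le\mathsf H(J)+\mathbb E\ln r_J$, which gives \eqref{eq:entropy}.
\end{proof}

The event in \eqref{eq:return} depends on a neighborhood of $x$ of bounded radius. The estimate therefore passes to distributional limits.

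\begin{remark}[Dependence on $k$]\label{rem:unions}
Let $\mathcal F$ be closed under induced subgraphs and disjoint unions, and suppose that the largest Fiedler value of an $m$-vertex member is of order $m^{-\alpha}$. For $k\le n/16$, take a disjoint union of $k$ extremal members of nearly equal sizes, with $n$ vertices in total. Its eigenvalue $\lambda_{k+1}$ is the least Fiedler value of a component, which is of order $(k/n)^\alpha$. By Theorem \ref{thm:main}, no member of $\mathcal F$ exceeds this by more than a constant factor.
\end{remark}

\begin{remark}[Size of the exceptional set]\label{rem:trees}
Let $S$ and $B$ be complete binary trees with $|S|\le|B|$, and join their roots by an edge. We claim that every eigenvector $u$ with eigenvalue $\theta>0$ that does not vanish identically on $S$ has $\theta\gtrsim1/|S|$.

By averaging over the automorphisms of $B$, we may assume that $u$ takes a single value $z_j$ at depth $j$ of $B$. Let $z$ be its value on the leaves of $B$, and put $d_i=z_i-z_{i-1}$. By Cauchy--Schwarz, $(z_j-z)^2\lesssim2^{-j/2}\sum_{i>j}2^{i/2}d_i^2$. Multiplying by $2^j$ and summing over $j$,
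$$
\sum_{x\in B}(u(x)-z)^2\lesssim\sum_i2^id_i^2\le\En(u).
$$
In particular, the root $o$ of $S$ has $(u(o)-z)^2\lesssim\En(u)$. For $x\in S$, let $c_i$ be the increment of $u$ along the $i^{\rm th}$ edge of the path from $o$ to $x$. Then $(u(x)-u(o))^2\le\sum_i2^ic_i^2$, and an edge at depth $i$ lies on at most $2^{-i}|S|$ such paths. Since $u\perp\mathbf 1$, we get $\|u\|^2\le\|u-z\|^2\lesssim|S|\,\En(u)$, proving the claim.

Take $\lambda=c/|S|$ for a small universal constant $c>0$, and put $\e=|S|/n$. By the claim, all $\e n$ vertices of $S$ have $e_\lambda(x)=1/n=\e\lambda/c$. The two trees can be chosen independently, so Theorem \ref{thm:planar} is optimal up to constants for all small $\lambda$ and $\e$.
\end{remark}

\subsection{Sphere packings}\label{sec:packings}

A metric space $Y$ with a Borel measure $\mu$ is {\em Ahlfors $d$-regular} if its closed balls satisfy $c_1\rho^d\le\mu(B(y,\rho))\le c_2\rho^d$ for $0<\rho\le\diam(Y)$. The upper bound then holds for all $\rho$. By volume comparison, there is a constant $K\ge1$ such that every ball of radius $2R$ is covered by $K$ balls of radius $R/2$.

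Following \cite{Lee18}, for $\tau,M\ge1$, a graph is {\em $(\tau,M)$-quasi-packed} in $Y$ if its vertices can be assigned Borel sets $\Phi_v\subseteq Y$, of diameters $D_v$, so that:
\begin{enumerate}
\item[(a)] $B(y_v,\rho_v)\subseteq\Phi_v\subseteq B(y_v,\tau\rho_v)$ for some $y_v\in Y$ and $\rho_v>0$;
\item[(b)] $\dist(\Phi_u,\Phi_v)\le\tau\min(D_u,D_v)$ for every edge $uv$;
\item[(c)] every ball of radius $\rho\ge0$ meets at most $M$ sets $\Phi_v$ with $D_v\ge\tau\rho$.
\end{enumerate}
This property passes to induced subgraphs, so we only have to bound $\lambda_2$. A single radial test function, of the kind used in \cite{Korevaar,GNY}, is enough.

\begin{lemma}\label{lem:ball}
Let $\nu$ be a measure on $Y$ with bounded support and finite total mass $m>0$. Suppose that all sufficiently small balls have mass less than $m/(2K)$. Then there are $y\in Y$ and $R>0$ such that
$$
h(z)=\min\{1,(2-\dist(y,z)/R)_+\}
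$$
satisfies $\nu\{h=1\}\ge m/(2K)$ and $\nu\{h=0\}\ge m/2$.
\end{lemma}

\begin{proof}
Let $R_0>0$ be the infimum of the radii of balls of mass at least $m/(2K)$. Choose such a ball $B(y,R)$ with $R<2R_0$. Every ball of radius $R/2$ has mass less than $m/(2K)$, so $B(y,2R)$ has mass less than $m/2$.
\end{proof}

For the rest of this subsection, implicit constants depend on $Y$, $\tau$, and $M$.

\begin{lemma}\label{lem:packfiedler}
A $(\tau,M)$-quasi-packed graph with $m\ge2$ vertices and maximum degree $\Delta$ has $\lambda_2\lesssim\Delta\,m^{-2/d}$, provided that $d\ge2$.
\end{lemma}

\begin{proof}
Since $\lambda_2\le2\Delta$, we may assume that $m>2KM$. By (c) with $\rho=0$, no point lies in more than $M$ of the sets $\Phi_v$. So Lemma \ref{lem:ball} applies to the sum of the unit masses at the points $y_v$. Put $f(v)=h(y_v)$, and let $\bar f$ be the mean of $f$. Then
$$
\|f-\bar f\|^2=\frac1m\sum_{\{u,v\}\subseteq V}(f(u)-f(v))^2\ge\frac m{4K} .
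$$

Let $R'=(3+\tau)R$. Put $\omega(v)=\min\{1,D_v/R\}$ if $\Phi_v$ meets $B(y,R')$, and $\omega(v)=0$ otherwise. We claim that every edge $uv$ satisfies
\begin{equation}\label{eq:edge}
|f(u)-f(v)|\le(2+\tau)\max\{\omega(u),\omega(v)\}.
\end{equation}
If the left side is non-zero, we may assume that $y_u\in B(y,2R)$. If $D_u\ge R$, then $\omega(u)=1$ and \eqref{eq:edge} holds. If $D_u<R$, then (b) shows that $\Phi_v$ also meets $B(y,R')$, and that $\dist(y_u,y_v)\le(2+\tau)\max(D_u,D_v)$. Since $h$ is $(1/R)$-Lipschitz with values in $[0,1]$, \eqref{eq:edge} holds again.

Among the sets $\Phi_v$ that meet $B(y,R')$, at most $M$ have $D_v\ge\tau R'$. The others lie in $B(y,(1+\tau)R')$, cover each point at most $M$ times, and have $\mu(\Phi_v)\gtrsim D_v^d$ by (a). Hence $\sum_v\omega(v)^d\lesssim1$. By \eqref{eq:edge} and H\"older's inequality,
$$
\En(f)\lesssim\Delta\sum_v\omega(v)^2\lesssim\Delta\,m^{1-2/d}.
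$$
Dividing by $\|f-\bar f\|^2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packing}]
We may assume that $G$ has an edge. By Lemma \ref{lem:packfiedler}, $G$ satisfies \eqref{eq:hyp} with $\alpha=2/d$ and $\Lambda\lesssim\Delta$. This gives the first bound for $k\le n/8$. For larger $k$, use $\lambda_k\le2\Delta$.

Now let $k\le8^{-d}n$. Put $s=\lfloor n(k/n)^{2/d}\rfloor$ and $r=n/(32k)$, so that $1\le s\le n/2$ and $r\ge1$. Delete the $s$ vertices of largest degree. The remaining graph $G'$ has at least $n/2$ vertices and maximum degree at most $\Delta_G(s)/s$.

Apply Lemmas \ref{lem:packfiedler} and \ref{lem:cut} and Theorem \ref{thm:partition} to $G'$, with the counting measure and $\delta=\frac12$. We obtain disjointly supported functions $f_P$, with supports of size at most $r$, such that at least $n/4$ vertices lie in some set $\{f_P=1\}$. Their total energy in $G'$ is
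$$
O\left(n\,r^{-2/d}\,\Delta_G(s)/s\right)=O(\Delta_G(s)).
$$
Extend them by zero to $G$. Each edge at a deleted vertex adds at most $1$ to the total energy. So $\sum_P\En(f_P)\le C'\Delta_G(s)$ in $G$, for some $C'=C'(Y,\tau,M)$.

Take $\lambda=32C'\Delta_G(s)/n$. By Lemma \ref{lem:test}, at most $n/8$ of the vertices in $\bigcup_P\{f_P=1\}$ have $e_\lambda(x)<1/(4r)$. Thus $\sum_xe_\lambda(x)\ge n/(32r)=k$, and $\lambda_k\le\lambda$.
\end{proof}

The pointwise bound of Theorem \ref{thm:main} and Corollary \ref{cor:walk} also apply to these graphs, with $\alpha=2/d$. Lee states his results for the normalized Laplacian. In a graph without isolated vertices its eigenvalues are at most those of $L$, so Theorem \ref{thm:packing} holds for them as well.

\subsection{Manifolds}

On a manifold we construct the cuts directly, so no discretization is needed. For surfaces we use the following classical fact.

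\begin{fact}[\cite{Hersch,YY}]\label{fact:YY}
Let $X$ be a closed orientable Riemannian surface of genus $g$, and let $U\subseteq X$ have positive area. There is a smooth map $F:X\to S^2\subset\mathbb R^3$ with $\int_UF=0$ and $\int_X|\nabla F|^2\le8\pi(g+1)$.
\end{fact}

Here $F$ is a nonconstant holomorphic map of degree at most $g+1$, composed with a M\"obius transformation that centers the image of the area measure on $U$. Hersch's lemma provides this transformation, since the image measure has no atoms.

\begin{proof}[Proof of Theorem \ref{thm:riem}]
It suffices to show that $X$ is $(\beta,\psi)$-divisible above every $r>0$, with $\psi(s)=\Lambda s^{-2/d}$ for suitable $\beta$ and $\Lambda$. Indeed, choose $r$ so that $1/(4r)=(\e\lambda)^{d/2}$. Then Theorem \ref{thm:local} and \eqref{eq:power} bound the exceptional volume by $O(d^2\beta^{-2}\Lambda\,\e\,|X|)$.

Fix a reference metric in the conformal class, and let $Y$ be the manifold with this metric. It is Ahlfors $d$-regular. Given $U$ with $|U|>0$, apply Lemma \ref{lem:ball} in $Y$ to the volume of $X$ restricted to $U$. The resulting $h$ is a $\frac1{2K}$-cut of $U$. The integral of $|\nabla h|^d$ is conformally invariant, so
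$$
\int_X|\nabla h|^d=\int_Y|\nabla h|^d\le R^{-d}\mu(B(y,2R))\le2^dc_2 .
$$
By H\"older's inequality, $\En_U(h)\le4c_2^{2/d}|U|^{1-2/d}$. Thus $\beta$ and $\Lambda$ depend only on $Y$.

For an orientable surface of genus $g$, take $F$ from Fact \ref{fact:YY}. Some coordinate $u$ of $F$ has $\int_Uu^2\ge|U|/3$. Since $|u|\le1$ and $\int_Uu=0$, we get $\int_Uu_+=\int_U(-u)_+\ge|U|/6$. Therefore
$$
\left|U\cap\{u\ge\tfrac1{12}\}\right|\ge\tfrac1{12}|U|
\qquad\text{and}\qquad
\left|U\cap\{u\le0\}\right|\ge\tfrac16|U| .
$$
So $h=\min\{1,12u_+\}$ is a $\frac1{12}$-cut of $U$, with $\En_U(h)\le144\cdot8\pi(g+1)$. We may take $\beta=\frac1{12}$ and $\Lambda=O(g+1)$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACS}
O.~Amini and D.~Cohen-Steiner.
\newblock A transfer principle and applications to eigenvalue estimates for graphs.
\newblock {\em Comment. Math. Helv.}, 93:203--223, 2018.

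\bibitem{BLR}
P.~Biswal, J.~R. Lee, and S.~Rao.
\newblock Eigenvalue bounds, spectral partitioning, and metrical deformations via flows.
\newblock {\em J. ACM}, 57(3), 2010.

\bibitem{Fred}
G.~N. Frederickson.
\newblock Fast algorithms for shortest paths in planar graphs, with applications.
\newblock {\em SIAM J. Comput.}, 16:1004--1022, 1987.

\bibitem{GNY}
A.~Grigor'yan, Y.~Netrusov, and S.-T. Yau.
\newblock Eigenvalues of elliptic operators and geometric applications.
\newblock In {\em Surveys in Differential Geometry IX}, pages 147--217. International Press, 2004.

\bibitem{Hersch}
J.~Hersch.
\newblock Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A-B}, 270:A1645--A1648, 1970.

\bibitem{HMT}
D.~Hume, J.~M. Mackay, and R.~Tessera.
\newblock Poincar\'e profiles of groups and spaces.
\newblock {\em Rev. Mat. Iberoam.}, 36:1835--1886, 2020.

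\bibitem{KNPP}
M.~Karpukhin, N.~Nadirashvili, A.~V. Penskoi, and I.~Polterovich.
\newblock An isoperimetric inequality for Laplace eigenvalues on the sphere.
\newblock {\em J. Differential Geom.}, 118:313--333, 2021.

\bibitem{KLPT}
J.~A. Kelner, J.~R. Lee, G.~N. Price, and S.-H. Teng.
\newblock Metric uniformization and spectral bounds for graphs.
\newblock {\em Geom. Funct. Anal.}, 21:1117--1143, 2011. arXiv:1008.3594.

\bibitem{KSJ}
B.~Kolbe and J.~Spalding-Jamieson.
\newblock On eigenvalue bounds for bounded genus graphs and minor-free graphs.
\newblock arXiv:2608.27179, 2026.

\bibitem{Korevaar}
N.~Korevaar.
\newblock Upper bounds for eigenvalues of conformal metrics.
\newblock {\em J. Differential Geom.}, 37:73--93, 1993.

\bibitem{Lee18}
J.~R. Lee.
\newblock Discrete uniformizing metrics on distributional limits of sphere packings.
\newblock {\em Geom. Funct. Anal.}, 28:1091--1130, 2018. arXiv:1701.07227.

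\bibitem{Lee21}
J.~R. Lee.
\newblock Conformal growth rates and spectral geometry on distributional limits of graphs.
\newblock {\em Ann. Probab.}, 49:2671--2731, 2021. arXiv:1701.01598.

\bibitem{LT}
R.~J. Lipton and R.~E. Tarjan.
\newblock Applications of a planar separator theorem.
\newblock {\em SIAM J. Comput.}, 9:615--627, 1980.

\bibitem{Mazya}
V.~G. Maz'ya.
\newblock {\em Sobolev Spaces}.
\newblock Springer, 1985.

\bibitem{OGT}
S.~Oveis Gharan and L.~Trevisan.
\newblock Partitioning into expanders.
\newblock In {\em Proceedings of SODA}, 2014. arXiv:1309.3223.

\bibitem{ST}
D.~A. Spielman and S.-H. Teng.
\newblock Spectral partitioning works: planar graphs and finite element meshes.
\newblock {\em Linear Algebra Appl.}, 421:284--305, 2007.

\bibitem{YY}
P.~Yang and S.-T. Yau.
\newblock Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds.
\newblock {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 7:55--63, 1980.

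\end{thebibliography}

\end{document}
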